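# The Horowitz–Myers energy inequality for general initial data in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Horowitz and Myers conjectured that the AdS soliton has the least energy among spacetimes with its toroidal asymptotics. Brendle and Hung proved the time-symmetric case in dimensions $3\le n\le7$. We prove the inequality for arbitrary initial data satisfying the dominant energy condition, in every dimension $n\ge3$, with a sharp momentum term. Trapped boundaries and arbitrary further ends are allowed. The only topological hypothesis is that the loops at infinity which contract in the interior form a cyclic group. For $n=3$ this always holds.

## 1. Introduction

Let $n\geq 3$, let $(T,\gamma)=\mathbb R^{n-1}/\Lambda$ be a flat torus, and put $b=z^{-2}(dz^2+\gamma)$ on $(0,z_0]\times T$. Tensor components refer to the $b$-orthonormal frame $-z\partial_z,\ z\partial_i$, with index $0$ for the first vector. A tensor is $O(z^a)$ if its components and all their derivatives along this frame are bounded by constant multiples of $z^a$. We write $\operatorname{av}$ for the mean value.

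Let $(M^n,g,k)$ be a smooth connected initial data set, complete as a metric space, possibly with boundary. Assume that it has an end $(0,z_0]\times T$ on which
$$e:=g-b=O(z^q),\qquad k=O(z^q),\qquad q>n/2 .$$
No asymptotics are imposed on other ends. With cosmological constant $-n(n-1)/2$, the energy and momentum densities are
$$\mu=\tfrac12\big(R+n(n-1)+(\operatorname{tr}k)^2-|k|^2\big),\qquad J=\operatorname{div}k-d\operatorname{tr}k .$$
We assume that the limits
$$E=\lim_{z\to0}z^{-n}\operatorname{av}_T\Big((n-1)e_{00}+z\partial_z\sum_{i\ge1}e_{ii}\Big),\qquad P_i=\lim_{z\to0}2z^{-n}\operatorname{av}_T k_{0i}$$
exist. After multiplication by $\operatorname{vol}(T)/16\pi G$, these are the usual energy and momentum [10, 11].

A boundary component is *weakly trapped* if $H+\operatorname{tr}_{\partial M}k\le0$ on it, or $H-\operatorname{tr}_{\partial M}k\le0$ on it. Here $H$ is the divergence of the unit normal pointing into $M$.

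**Theorem 1.** *Suppose that $\mu\ge|J|$ and that every component of $\partial M$ is weakly trapped. Suppose that the kernel of $\Lambda=\pi_1(T)\to\pi_1(M)$ is contained in $\mathbb Z\xi$, where $0\ne\xi\in\Lambda$. Let $P^\perp$ be the component of $P$ orthogonal to $\xi$. Then*
$$E\ \ge\ |P^\perp|-\Big(\frac{4\pi}{n|\xi|}\Big)^n .$$

The AdS soliton whose contractible circle is $\xi$ has $E=-(4\pi/n|\xi|)^n$. Equality also occurs with $P^\perp\neq0$, as shown at the end of Section 3.

Two special cases are worth stating.

* If $\pi_1(T)\to\pi_1(M)$ is injective, then $E\ge|P|$. To see this, let $|\xi|\to\infty$ with the direction of $\xi$ becoming orthogonal to $P$.
* If $n=3$, the kernel is always cyclic. Indeed, after passing to the orientation cover, two loops in $T$ that bound in $M$ have intersection number zero. So $E\ge-(4\pi/3\sigma)^3$ for every topology, where $\sigma$ is the systole of $T$.

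### Previous results

Horowitz and Myers [16, §4.1] stated their conjecture for $n=4$, both for general solutions of Einstein's equations (their Conjecture 2) and for time-symmetric ones (their Conjecture 3). Symmetric cases were verified in [3].

The best previous result is due to Brendle and Hung [6]. They assume that $3\le n\le7$, that $R\ge-n(n-1)$, that $M$ has one end and no boundary, and that the projection $S^1\times T^{n-2}\to T^{n-2}$ extends over $M$. They prove $E\ge-(4\pi/n\sigma)^n$, where $\sigma\le|\xi|$ is the least length of a loop that winds around the $S^1$ factor. They treat the equality case in [7]. The dominant energy condition gives their curvature bound when $\operatorname{tr}k=0$, but not in general.

For general $k$, spinors give $E\ge|P|$ when the spin structure is compatible with the Killing spinors at infinity [11]. This fails for the soliton. Nonspin results giving $E\ge0$ for toroidal ends, such as [14], are Riemannian. The recent spacetime theorems in all dimensions [9, 15] concern asymptotically flat or hyperboloidal ends.

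### What is new

Theorem 1 allows arbitrary $k$, and so proves the inequality in Conjecture 2 of [16] under the stated topological hypothesis. It also removes the restriction $n\le7$, which is new even for $k=0$. It adds the momentum term, and it allows black hole boundaries and further ends.

We do not classify the case of equality. For $n\ge4$ we do not treat kernels of rank at least two.

### Method

Our approach resembles that of Li [18]. He localizes the hyperbolic positive mass theorem to a mean curvature comparison with horospheres. He then passes to a stable hypersurface of prescribed mean curvature, and uses a positive solution of its stability operator to transfer both the interior and the boundary inequality one dimension down.

Here the energy is localized to the mean curvature of a single horospherical torus $\{z=z_*\}$, and the descent is repeated until a surface remains. As in [6], the hypersurfaces are transverse to the horospheres. There are two new difficulties.

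1. The first hypersurface is marginally outer trapped. It minimizes nothing, and the momentum enters its boundary term. We replace the free boundary condition by an ordered periodic family of Plateau solutions and a pigeonhole argument. This is a variant of the height picking of Schoen–Yau and of [13].
2. In high dimensions we blow up the singular set conformally, following [4, 8] (see also [5]). The blow-up does not preserve the sharp weighted scalar curvature bound. We show that it preserves a pointwise *alternative* between two such bounds, and that this alternative still gives the sharp constant.

## 2. The induction

Decrease $q$ so that $n/2<q<n-1$. In particular $q>1$.

A **datum** of dimension $m$, where $2\le m\le n$, is a connected orientable Riemannian manifold $(X^m,g)$, possibly incomplete, with an end $(0,z_0]\times T$ and the following structure.

* $T$ is a flat $(m-1)$-torus whose lattice contains $\xi$ as a primitive vector. Every homomorphism $\pi_1(T)\to\mathbb Z$ that kills $\xi$ extends to $\pi_1(X)$.
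* If $m=n$, then $X$ carries a symmetric tensor $k$, its boundary is weakly trapped, and we set $Y=0$. If $m<n$, then $X$ has no boundary and carries a one-form $Y$, and we set $k=0$.
* The tensors $e=g-b$, $k$ and $\upsilon:=Y+(n-m)\,dz/z$ are $O(z^q)$.
* If $m\ge3$, a unit vector $v\perp\xi$ is given such that $x=\langle v,\cdot\rangle$ maps the lattice onto $L\mathbb Z$ for some $L>0$.

Such vectors $v$ are dense in the unit sphere of $\xi^\perp$.

The **bounds** of a datum are $T$, $v$, $z_0$ and the constants in $O(z^q)$. A constant is **uniform** if it depends only on $n$, $q$ and the bounds. Estimates written with $O(\cdot)$ are uniform.

Define
$$\mathfrak e=(n-1)e_{00}+z\partial_z\sum_{i\ge1}e_{ii}-2\upsilon_0+2k_{0x},\qquad \mathfrak m(z)=z^{-n}\operatorname{av}_T\mathfrak e .$$
Let $\eta$ be the unit normal of $\{z=\text{const}\}$ pointing towards $z=0$, and let $H$ be its mean curvature. For $m<n$, linearization gives
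$$2\big(n-1-H-Y(\eta)\big)=\mathfrak e+2\sum_{i\ge1} z\partial_ie_{0i}+O(z^{2q}).\tag{2.1}$$

For $m<n$ and $N\in\{n,-1\}$ put
$$S_N=R-2\operatorname{div}Y-\Big(1+\frac1{N-m}\Big)|Y|^2 .$$
A datum with $m<n$ is **$\varepsilon$-admissible** if $S_n+n(n-1)\ge0$ on the end and
$$\max\{S_n+n(n-1),\ S_{-1}\}\ge-\varepsilon\quad\text{on }X.\tag{2.2}$$
For $m=n$, $\varepsilon$-admissible simply means $\mu\ge|J|$.

A datum is **$(z_*,D)$-complete** if the points of $X\setminus\{z<z_*\}$ within distance $D$ of $\{z=z_*\}$ form a compact set. This weakening of completeness is in the spirit of the shielding principle of [17].

**Proposition 2 (descent).** *Fix bounds in dimension $m\ge3$. There are uniform constants $C,\bar z>0$ and bounds in dimension $m-1$ with the following property. Let $z_*<\bar z$ and $\varepsilon,D>0$. Let $X$ be an $\varepsilon$-admissible, $(z_*,D)$-complete datum with the given bounds and with $\mathfrak m(z_*)\le0$. Then there is a $2\varepsilon$-admissible, $(z_*,D)$-complete datum $X'$ of dimension $m-1$, with the new bounds, such that*
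$$\mathfrak m'(z_*)\le\mathfrak m(z_*)+Cz_*^{2q-n}.$$

**Proposition 3 (surfaces).** *Let $X$ be an $\varepsilon$-admissible, $(z_*,D)$-complete datum of dimension $2$, with $\varepsilon\le1$. Let $\kappa$ be the geodesic curvature of $\Gamma=\{z=z_*\}$, and put $a=\sqrt{(n-1)^2+(n-1)\varepsilon/n}$. Then*
$$\frac1{|\Gamma|}\int_\Gamma\big(\kappa+Y(\eta)\big)\le a\coth\frac{aD}4+\frac12\Big(\frac{4\pi}{n|\Gamma|}\Big)^n .$$

**Proof of Theorem 1.** Choose a finite-index sublattice $\Lambda'\subset\Lambda$ in which $\xi$ is primitive. Pass to the cover of $M$ whose fundamental group is the image of $\Lambda'$. The kernel lies in $\mathbb Z\xi\subset\Lambda'$, so this cover has an end with torus $\mathbb R^{n-1}/\Lambda'$ and with the same $E$ and $P$.

The fundamental group of the cover is $\Lambda'$ modulo the kernel. Hence the extension property holds. The cover is orientable because every loop is homotopic into the end. For each allowed $v$, we therefore have an $n$-dimensional datum with $\mathfrak m(z)\to E+\langle P,v\rangle$.

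Put $m_0=(4\pi/n|\xi|)^n$, and suppose that $E+\langle P,v\rangle<-m_0-\beta$ for some $\beta>0$. Apply Proposition 2 a total of $n-2$ times, starting with $2^{2-n}\varepsilon$. For all small $z_*$ and all $\varepsilon,D$, we obtain an $\varepsilon$-admissible, $(z_*,D)$-complete surface with $\mathfrak m(z_*)\le-m_0-\beta$. Its bounds do not depend on $z_*$, $\varepsilon$ or $D$.

The torus of this surface is a circle of length $|\xi|$, so $|\Gamma|=|\xi|z_*^{-1}(1+O(z_*^q))$. By (2.1) and Proposition 3,
$$n-1+\tfrac12(m_0+\beta)z_*^n-Cz_*^{2q}\le a\coth\frac{aD}4+\tfrac12m_0z_*^n(1+Cz_*^q).$$
Let $\varepsilon\to0$ and $D\to\infty$, so that the first term on the right tends to $n-1$. Since $2q>n$, the resulting inequality fails for small $z_*$.

Thus $E+\langle P,v\rangle\ge-m_0$ for a dense set of unit vectors $v\perp\xi$, and the theorem follows. ∎

Sections 3–6 prove Proposition 2, and Section 7 proves Proposition 3.

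## 3. Curvature identities

**Lemma 4.** *If $m<n$ and $S_n+n(n-1)\ge0$ on the end, then $\mathfrak m(z)\ge-C$ for all $z\le z_0$, with $C$ uniform.*

*Proof.* We claim that
$$\operatorname{av}_T\big(S_n+n(n-1)\big)=(n-z\partial_z)\operatorname{av}_T\mathfrak e+O(z^{2q}).$$
The linearization of $S_n$ at $e=\upsilon=0$ commutes with translations of $T$. So it suffices to check the claim for translation-invariant $e$ and $\upsilon$.

In that case the tori are flat and equidistant. Let $A$ be their second fundamental form and put $\mathcal H=H+Y(\eta)$. Then $R=-2\eta(H)-H^2-|A|^2$ and $\operatorname{div}Y=\eta(Y(\eta))+HY(\eta)$. Hence
$$S_n=-2\eta(\mathcal H)-\mathcal H^2-|A|^2-\frac{Y(\eta)^2}{n-m}+O(z^{2q}).$$
Expanding about $A=g$ and $Y(\eta)=n-m$ gives
$$S_n+n(n-1)=-2(\eta+n)(\mathcal H-n+1)+O(z^{2q}).$$
The claim now follows from (2.1). It implies $-z\partial_z\mathfrak m\ge-Cz^{2q-n}$, and we integrate from $z$ to $z_0$. ∎

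For a tangent vector $\nu$ set
$$F(\nu)=Y(\nu)+\operatorname{tr}k-k(\nu,\nu).$$
Let $\Sigma$ be a hypersurface with unit normal $\nu$ and second fundamental form $A$, satisfying $H+F(\nu)=0$. A *Jacobi field* is a function $\varphi$ such that the variation $\varphi\nu$ preserves this equation to first order. Given a positive Jacobi field, define on $\Sigma$
$$\omega=d\log\varphi,\qquad W=k(\nu,\cdot)|_\Sigma,\qquad Y'=Y|_\Sigma+\omega-W .\tag{3.1}$$
Let $S'_N$ denote the weighted curvatures of $(\Sigma,g|_\Sigma,Y')$.

**Lemma 5.** *If $m=n$, then*
$$S_n'+n(n-1)=2(\mu+J(\nu))+\big|A+k|_\Sigma\big|^2.$$
*If $m<n$, then $S'_N\ge S_N$ for $N=n$ and for $N=-1$. In both cases*
$$S'_{-1}\ge\Big(1+\frac1{2m}\Big)|Y'|^2-C,\tag{3.2}$$
*where $C$ depends only on local bounds for the ambient data.*

*Proof.* For $m=n$ the Jacobi equation is [1; 13]
$$-\Delta\varphi+2\langle W,d\varphi\rangle+\Big(\tfrac12R_\Sigma+\tfrac12n(n-1)-\mu-J(\nu)-\tfrac12\big|A+k|_\Sigma\big|^2+\operatorname{div}W-|W|^2\Big)\varphi=0.$$
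Divide by $\varphi$. The terms involving $\varphi$ and $W$ add up to $-\operatorname{div}Y'-|Y'|^2$. This proves the identity. Estimate (3.2) follows because $S'_{-1}=S'_n+(1+\frac1n)|Y'|^2$.

For $m<n$ the Jacobi equation is
$$-\Delta\varphi-\langle Y,d\varphi\rangle-\big(\operatorname{Ric}(\nu,\nu)+|A|^2-(\nabla_\nu Y)(\nu)\big)\varphi=0 .$$
We use $H=-Y(\nu)$ together with
$$2\big(\operatorname{Ric}(\nu,\nu)+|A|^2\big)=R-R_\Sigma+|A|^2+H^2,$$
$$\operatorname{div}Y=\operatorname{div}_\Sigma(Y|_\Sigma)+HY(\nu)+(\nabla_\nu Y)(\nu).$$
The result is
$$R_\Sigma-2\operatorname{div}_\Sigma Y'-|Y'|^2=R-2\operatorname{div}Y-|Y|^2+|A|^2+|\omega|^2 .$$
Since $\omega=Y'-Y|_\Sigma$, this gives (3.2). It also gives
$$S'_N-S_N=|A|^2+|\omega|^2+\frac{|Y|^2}{N-m}-\frac{|Y'|^2}{N-m+1}.$$
For $N=n$ the right side is nonnegative by Cauchy–Schwarz. For $N=-1$ it is nonnegative because
$$|Y|^2=|Y'-\omega|^2+H^2\le(m+1)\Big(\frac{|Y'|^2}m+|\omega|^2\Big)+(m-1)|A|^2.\qquad∎$$

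**Sharpness of Theorem 1.** Let $V=1-r^{-n}$, $\beta\ge0$ and $\varphi=r\sqrt{1+\beta r^{-n}}$. Let $\theta$ have period $4\pi/n$. On $\mathbb R^2\times T^{n-2}$ put
$$g=\frac{dr^2}{r^2V}+r^2V\,d\theta^2+r^2|dy|^2+\varphi^2dx^2,$$
$$k=\varphi\,(W\otimes dx+dx\otimes W),\qquad W=d\log(\varphi/r).$$
For $\beta=0$ this is the soliton.

The slices $x=\text{const}$ have $A=k|_\Sigma=0$, Jacobi field $\varphi$, and $Y'=d\log r$. So $S'_n=-n(n-1)$, just as for the soliton, and Lemma 5 gives $\mu+J(\nu)=0$. Moreover $J$ is normal to the slices, and
$$J(\nu)=\varphi^{-2}\operatorname{div}_\Sigma(\varphi^2W)=-\tfrac12\beta n^2r^{2-2n}\varphi^{-2}\le0 .$$
Hence $\mu=|J|$. With $z=1/r$ one finds $E=n\beta-1$ and $|P^\perp|=n\beta$, so equality holds in Theorem 1.

## 4. An ordered family of hypersurfaces

Let $X$ be as in Proposition 2. Until the end of Section 6 we assume $\partial X=\emptyset$.

The homomorphism $x:\pi_1(T)\to L\mathbb Z$ extends to $\pi_1(X)$ and defines an infinite cyclic cover $\tilde X$. The end lifts to $(0,z_0]\times T'\times\mathbb R$, with coordinates $(z,y,x)$. Here $T'\subset T$ is the subtorus orthogonal to $v$. The generating deck transformation adds $L$ to $x$ and translates $y$.

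Let $X_D$ be the union of the end and the closed $D$-neighbourhood of $\{z=z_*\}$. Choose a smooth domain $X_0$ that contains $X_D$ in its interior $U$ and is compact outside $\{z<z_0\}$. Let $\tilde U\subset\tilde X$ be the preimage of $U$.

A set $\Omega$ is *$\lambda$-minimizing* in an open set if
$$\operatorname{Per}(\Omega)\le\operatorname{Per}(\Omega')+\lambda\operatorname{vol}(\Omega\triangle\Omega')$$
for all compactly supported modifications $\Omega'$ there. We use the following standard facts in ambient dimension $m$ ([12, Appendix A], [19, Part III]).

* **(G1)** $\partial\Omega$ is a $C^{1,\alpha}$ hypersurface outside a closed singular set. This set has Hausdorff dimension at most $m-8$, and is empty if $m\le7$.
* **(G2)** Sequences of $\lambda$-minimizers, also with respect to smoothly converging metrics, subconverge in $L^1_{loc}$ to $\lambda$-minimizers. The boundaries converge locally in Hausdorff distance, and as $C^{1,\alpha}$ graphs near regular points of the limit.
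* **(G3)** A boundary point is regular if $\Omega$ or its complement contains a ball tangent at that point.

We say that $\Omega$ *solves* $H+F=h$ if it is locally $\lambda$-minimizing and its regular boundary satisfies this equation with respect to the outward normal. By (G2) and Schauder estimates, this property passes to limits when $\lambda$ is locally bounded along the sequence. The convergence is then smooth near regular points.

**Lemma 6.** *There are sets $\Omega_t\subset\tilde U$, for $t\in L\mathbb Q$, that solve $H+F=0$ with local constants $\lambda$ independent of $t$. They have the following properties.*

1. *$\Omega_t\subset\Omega_{t'}$ for $t<t'$, and $\Omega_{t+L}$ is the deck translate of $\Omega_t$.*
2. *For $z$ below a uniform constant, $\Omega_t=\{x<f_t(z,y)\}$ with $f_t-t=O(z^{q+1})$.*
3. *The differences $f_{t'}-f_t$ solve linear equations $\mathcal Lu=0$, where*
$$\mathcal L=\mathcal L_0+\sum_{|I|\le2}O(z^q)\,z^{|I|}\partial^I,\qquad \mathcal L_0=z^2(\partial_z^2+\Delta_y)-(n-1)z\partial_z .\tag{4.1}$$

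*Proof.* **Step 1: closed manifolds.** We use the regularized Jang equation of Schoen and Yau [20], as in [2, 12]. Consider a closed manifold $Z$ with smooth $g,F,h$. For $0<\tau\le1$ we solve
$$\operatorname{div}\nu_w+F(\nu_w)=h+\tau w,\qquad \nu_w=\frac{\nabla w}{\sqrt{1+|\nabla w|^2}} .$$
The maximum principle bounds $\tau|w|$. At a maximum of $|\nabla w|$, differentiating the equation along $\nabla w$ gives $\tau|\nabla w|^2\le C|\nabla w|$. The continuity method, applied to $(sF,sh)$ for $s\in[0,1]$, therefore gives a smooth solution. By the maximum principle it is unique, and it decreases when $h$ increases.

We also need a local estimate. On a small ball $B_r(p)$, the function $w-\sqrt{r^2-d(p,\cdot)^2}$ attains its minimum at an interior point $p'$. There $\operatorname{div}\nu_w\ge-C$, and $w(p)\ge w(p')$. This and the symmetric argument give
$$\inf_{B_r(p)}h-C\le-\tau w(p)\le\sup_{B_r(p)}h+C,\tag{4.2}$$
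where $C$ depends only on $r$ and on $g,F$ in the ball.

Thus $\operatorname{div}\nu_w$ is bounded in terms of local data. Apply the divergence theorem to the unit normal of the graph, extended by vertical translation. It shows that the epigraph $\{(p,s):s>w(p)\}$ is $\lambda$-minimizing in cylinders $O\times\mathbb R$, with $\lambda$ depending only on the data near $O$.

As $\tau\to0$, a subsequence of epigraphs converges to a solution of $H+F=h$ in $Z\times\mathbb R$. The upward translates of this limit decrease to a cylinder $\Omega\times\mathbb R$, and $\Omega$ solves $H+F=h$ in $Z$.

For countably many functions $h$ we use one common subsequence. Then $\Omega$ increases with $h$, and the construction commutes with symmetries of $(Z,g,F)$. By (4.2), $\Omega$ contains a neighbourhood of $p$ if $h$ is sufficiently large on $B_r(p)$. It misses a neighbourhood of $p$ if $-h$ is sufficiently large there.

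**Step 2: forcing the position at infinity.** Let $j$ be large and put $\delta=1/j$. Double $X_0\cap\{z\ge\delta/8\}$, and extend $g$ and $F$ arbitrarily from the first copy. The homomorphism to $L\mathbb Z$ extends to the double. Let $Z_j$ be the associated $j$-fold cyclic cover, so that $x\in\mathbb R/jL\mathbb Z$ on the lifted end.

Fix a smooth nondecreasing function $\vartheta$ with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$. Fix a cutoff $\chi\ge0$ supported in $(\frac14,3)$ and equal to $1$ on $[\frac13,2]$. For $t_0<t<t_0+jL$ in $L\mathbb Q$ put
$$h=K_j\,\chi\Big(\frac z\delta\Big)\Big(2\vartheta\Big(\frac{x-t_0}\delta\Big)\vartheta\Big(\frac{t-x}\delta\Big)-1\Big),\qquad t_0\le x\le t_0+jL,$$
and extend $h$ by zero.

Take $K_j$ large, independently of $t_0$ and $t$, and let $\Omega$ be the set given by Step 1. In the layer $\delta/2\le z\le\delta$, the points with $t_0+2\delta\le x\le t-2\delta$ are interior to $\Omega$. Those with $t+\delta\le x\le t_0+jL-\delta$ are exterior to it.

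Consider the half-cylinders
$$C_s=\{(x-c)^2+z^2=s^2,\ z\ge\delta/2\}.$$
With the outward normal they satisfy
$$H+F=-(n-2)z/s+O(z^q).$$
With the inward normal the leading term changes sign. Since $q>1$, there is a uniform $\rho>0$ such that the leading term dominates for $s\le\rho$.

Suppose that $[c-\rho,c+\rho]\subset[t_0+2\delta,t-2\delta]$. Then $C_\delta$ and the edges of all the $C_s$ are interior to $\Omega$. Increase $s$ from $\delta$ to $\rho$. A first point of contact with $\partial\Omega$ would be regular by (G3). Comparing mean curvatures there would give $h<0$, whereas $h\ge0$ in this region. So all these $C_s$ lie in $\Omega$. In the same way, the half-cylinders to the right of $t+\delta$ lie outside $\Omega$.

Let $j\to\infty$ along a diagonal subsequence, and then take the increasing limit $t_0\to-\infty$. On each compact subset of $\tilde U$ we eventually have $h=0$, with $\lambda$ independent of $j,t_0,t$. We obtain solutions $\Omega_t$ with property 1. The half-cylinders show that, for $z<\rho$,
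$$\{x<t-z^2/\rho\}\subset\Omega_t\subset\{x\le t+z^2/\rho\}.\tag{4.3}$$

**Step 3: asymptotics.** Near a point of $\{x=t\}$ at height $z$, rescale the coordinates by $1/z$. The metric and $\lambda$ are then uniformly controlled, and (4.3) confines $\partial\Omega_t$ to a slab of width $O(z)$. By (G2), for uniformly small $z$ the boundary is a graph $x=f_t$ with small rescaled $C^{1,\alpha}$ norm.

For $e=\upsilon=k=0$, the graph of a function $f$ has
$$H+F=-z\operatorname{div}\frac{Df}{\sqrt{1+|Df|^2}}+\frac{(n-1)\partial_zf}{\sqrt{1+|Df|^2}} .$$
In general the equation therefore takes the form
$$\mathcal L_0f=z\,\mathcal R_0(Df,zD^2f)+z\,\mathcal R_1(z,y,f;Df,zD^2f).\tag{4.4}$$
Both remainders are smooth and affine in the last argument. The term $\mathcal R_0$ vanishes to third order at the origin. The term $\mathcal R_1$, and its derivatives in the last two arguments, are $O(z^q)$ when those arguments are bounded.

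Schauder estimates and (4.3) give $f_t-t=O(z^2)$. Suppose that $f_t-t=O(z^p)$ with $2\le p<q+1$. Then $\mathcal L_0(f_t-t)=O(z^{p'})$, where $p'=\min\{3p-2,\,q+1\}<n$. Since $\mathcal L_0z^{p'}=-p'(n-p')z^{p'}$, the maximum principle and Schauder estimates give $f_t-t=O(z^{p'})$. Finitely many such steps prove property 2.

Subtracting two copies of (4.4) proves property 3, because $z\partial_x\mathcal R_1=O(z^q)$. ∎

## 5. Choosing a hypersurface

**Lemma 7.** *There are uniform constants $0<z_2<z_1$ and $c>0$ with the following property. Let $\mathcal L$ be as in (4.1). Let $u\ge0$ solve $\mathcal Lu=0$ on $(0,2z_1)\times T'$, with $u\to1$ uniformly as $z\to0$. Put $\alpha=\max u(z_1,\cdot)$. Then $u=u_0+u_1$, where both terms solve the equation and, for $z\le z_2$,*
$$u_0=1+O(z^q),\quad u_0\ge\tfrac12,\qquad u_1=\alpha\,O(z^n),\qquad \operatorname{av}_{T'}z\partial_zu_1\ge c\,\alpha z^n .$$

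*Proof.* Since $1<q<n$, we can choose $z_1$ so that on $(0,2z_1)$
$$\mathcal L(1+z)<0,\qquad\mathcal Lz^q\le-cz^q,\qquad\mathcal L(z^n-z^{n+1})<0<\mathcal L(z^n+z^{n+1}).$$
The first inequality gives the maximum principle for $\mathcal L$. Harnack's inequality gives $u\ge c\alpha$ on $\{z=z_1\}$.

Solve Dirichlet problems on $(\delta,z_1)\times T'$ and let $\delta\to0$, using the supersolution $z^n-z^{n+1}$. This gives a solution $u_1$ that equals $u$ at $z_1$ and vanishes at $z=0$. The two barriers $z^n\pm z^{n+1}$ give
$$c\alpha z^n\le u_1\le C\alpha z^n .$$
The function $u_0=u-u_1$ vanishes at $z_1$, tends to $1$ at $z=0$, and satisfies $\mathcal L(u_0-1)=O(z^q)$. The barrier $z^q$ gives $|u_0-1|\le Cz^q$. Schauder estimates bound the derivatives of both functions.

Finally, let $\bar u=\operatorname{av}_{T'}u_1$. Averaging the equation gives $z\partial_z(z\partial_z-n)\bar u=\alpha\, O(z^{n+q})$. Integrating from $0$ gives $z\partial_z\bar u=n\bar u+\alpha\, O(z^{n+q})$. The last estimate follows for small $z_2$. ∎

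From now on $z_*<\bar z:=z_2/2$.

**Lemma 8.** *There is a solution $\Omega\subset\tilde U$ of $H+F=0$ whose boundary in $\{z\le z_2\}$ is a graph over $(0,z_2]\times T'$, with the following property. The component $\Sigma$ of the regular boundary containing this graph carries a positive Jacobi field. With $Y'$ as in (3.1), the end of $(\Sigma,g|_\Sigma,Y')$ has uniform bounds, and*
$$\mathfrak m'(z_*)\le\mathfrak m(z_*)+Cz_*^{2q-n}.$$

*Proof.* **Step 1: pigeonhole.** With all terms evaluated at $z=z_*$, set
$$\Psi(t)=\int_0^t\operatorname{av}_{T'}\mathfrak e\,dx+2\operatorname{av}_{T'}z\partial_zf_t .$$
Periodicity gives $\Psi(L)-\Psi(0)=Lz_*^n\mathfrak m(z_*)$. Divide $[0,L]$ into $j$ equal intervals. One of them, $[t_j,t_j']$, satisfies
$$\frac{\Psi(t_j')-\Psi(t_j)}{t_j'-t_j}\le z_*^n\mathfrak m(z_*).\tag{5.1}$$

Lemma 7 applies to $u^{(j)}=(f_{t'_j}-f_{t_j})/(t_j'-t_j)$. By (5.1), the quantity $\operatorname{av}_{T'} z\partial_zu^{(j)}$ at $z_*$ is bounded above independently of $j$. So the corresponding numbers $\alpha_j$ are bounded, at this stage by a constant depending on $z_*$.

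Pass to a subsequence along which
$$t_j\to t,\quad f_{t_j}\to f,\quad u^{(j)}\to u,\quad \Omega_{t_j}\to\Omega,\quad\Omega_{t_j'}\to\Omega'\supset\Omega .$$
Then $f_{t_j'}\to f$ as well. The function $u\ge0$ solves the linearization of (4.4) at $f$, which has the form (4.1), and it tends to $1$ at $z=0$. Moreover
$$z_*^{-n}\operatorname{av}_{T'}\big(\mathfrak e|_{x=t}+2z\partial_zu\big)\big|_{z=z_*}\le\mathfrak m(z_*).\tag{5.2}$$

**Step 2: the Jacobi field.** Consider the set of points of $\Sigma$ near which $\partial\Omega$ and $\partial\Omega'$ coincide. It is open and contains the end. It is also closed in $\Sigma$: a limit point is regular for $\Omega'$ by (G3), and the strong maximum principle applies there. So this set is all of $\Sigma$.

Over compact subsets of $\Sigma$, the boundaries $\partial\Omega_{t_j}$ and $\partial\Omega_{t'_j}$ are therefore ordered normal graphs that tend smoothly to zero. Divide their difference by $t_j'-t_j$. The quotient is a nonnegative solution of a linear elliptic equation that converges to the Jacobi equation. On the end it converges to $u\,g(\partial_x,\nu)$.

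By Harnack's inequality, a subsequence converges on all of $\Sigma$ to a Jacobi field $\varphi>0$. On the end, $\varphi=u\,g(\partial_x,\nu)$.

**Step 3: the new mass.** Let $\hat u=1+O(z^q)$ be any positive function on the end, and form $Y'$ from $\hat\varphi=\hat u\,g(\partial_x,\nu)$. Use $(z,y)$ as coordinates on $\Sigma$. Since $f-t=O(z^{q+1})$, the following hold up to errors $O(z^{2q})$:
$$e'_{ab}=e_{ab},\qquad \log (z\hat\varphi)=(\hat u-1)+\tfrac12e_{xx},\qquad \upsilon'_a=\upsilon_a-k_{ax}+\big(d\hat u+\tfrac12de_{xx}\big)_a .$$
Here $a,b\neq x$, and ambient tensors are evaluated at $x=t$.

The frame vector with index $0$ is $-z\partial_z$. So the term $-2\upsilon_0'$ restores the term $z\partial_ze_{xx}$ that is missing from the trace over $T'$. Consequently
$$\mathfrak m'(z)=z^{-n}\operatorname{av}_{T'}\big(\mathfrak e|_{x=t}+2z\partial_z\hat u\big)+O(z^{2q-n}).\tag{5.3}$$

**Step 4: uniformity.** Write $u=u_0+u_1$ as in Lemma 7, and first take $\hat u=u_0$. This gives a positive Jacobi field on the end, with uniform bounds. By Lemma 5, $S_n'+n(n-1)\ge0$ there. Lemma 4, which involves only the end, and (5.3) then give
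$$z_*^{-n}\operatorname{av}_{T'}\big(\mathfrak e|_{x=t}+2z\partial_zu_0\big)\big|_{z=z_*}\ge-C .$$
Subtracting this from (5.2) yields $2c\alpha\le\mathfrak m(z_*)+C\le C$.

Hence $u=1+O(z^q)$ with uniform constants. Now (5.3) with $\hat u=u$, together with (5.2), proves the lemma. ∎

## 6. The singular set, and the proof of Proposition 2

The constants in this section need not be uniform, since we make no change on the end. Put $d=m-1=\dim\Sigma$.

Consider paths in $\Sigma\setminus\{z<z_*\}$ of length at most $D$ that start on $\Sigma\cap\{z=z_*\}$. They project into a compact subset of $U$ and have bounded length, so they all stay in a compact subset of $\tilde U$. Let $O\Subset\tilde U$ be an open neighbourhood of that subset.

Let $X'$ be the component of $\Sigma\cap(O\cup\{z<z_2\})$ that contains the end $\{z\le\bar z\}$. It is two-sided, hence orientable. The group $\pi_1(T')$ is a direct summand of $\pi_1(T)$. So a homomorphism $\pi_1(T')\to\mathbb Z$ that kills $\xi$ extends to $\pi_1(T)$, then to $\pi_1(X)$, and pulls back to $\pi_1(X')$.

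Thus $X'$ is a datum, and it is $\varepsilon$-admissible by Lemma 5. Let $\mathcal S$ be the compact set of singular points of $\partial\Omega$ in $\overline O$. If $\mathcal S$ is empty, then $X'$ is $(z_*,D)$-complete and we are done. Otherwise $d\ge7$, and $\mathcal S$ has zero $(d-6)$-dimensional Hausdorff measure by (G1).

### A blow-up function

Let $K\ge1$ be a constant, to be fixed below. For $p\in\mathcal S$, let $\rho_p$ be the ambient distance to $p$. The mean curvature $H=-F$ is bounded near $\mathcal S$, so $\Delta_\Sigma\rho_p^2\ge2d-C\rho_p$ near $p$. Hence
$$\Delta_\Sigma\rho_p^{3-d}+K|\nabla\rho_p^{3-d}|\le-(d-3)\rho_p^{1-d}\big(1-(C+K)\rho_p\big).$$

Fix a cutoff $\zeta\ge0$ equal to $1$ near $0$. Take its support so small that this estimate applies on the support of $G_p=\zeta(\rho_p)\rho_p^{3-d}$, and that $G_p$ vanishes on $\{z\le z_2\}$. Then $G_p$ is smooth on $\Sigma$, and
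$$\Delta_\Sigma G_p+K|\nabla G_p|\le C_K$$
with $C_K$ independent of $p$.

Cover $\mathcal S$ by finitely many balls $B_{r_i}(p_i)$, with $p_i\in\mathcal S$ and $C_K\sum r_i^{d-6}\le\varepsilon$. We can take the radii so small that $\zeta=1$ on $[0,2r_i]$ and $2^{3-d}r_i^{-1}>D^2$. Put
$$G=\sum_ir_i^{d-6}G_{p_i},\qquad\psi=\tfrac12\log(1+G)\ge0,$$
$$\hat g=e^{2\psi}g|_\Sigma,\qquad\hat Y=Y'-(d-2)\,d\psi .$$

On $B_{2r_i}(p_i)$ we have $G\ge2^{3-d}r_i^{-3}$. A path from the end to $B_{r_i}(p_i)$ therefore has $\hat g$-length greater than $D$. Since $\hat g\ge g$, the points outside $\{z<z_*\}$ within $\hat g$-distance $D$ of $\{z=z_*\}$ stay in a compact subset of $X'$. So $(X',\hat g)$ is $(z_*,D)$-complete.

### Admissibility

The inequality $\Delta G+K|\nabla G|\le\varepsilon$ gives
$$-2\Delta\psi\ge4|d\psi|^2+2K|d\psi|-\varepsilon .\tag{6.1}$$
The conformal transformation laws for scalar curvature and divergence give
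$$e^{2\psi}\hat S_N=S'_N-2\Delta\psi+\frac{d-2}{N-d}\Big(2\langle Y',d\psi\rangle-(N-2)|d\psi|^2\Big).\tag{6.2}$$

For $N=-1$, the last term is at least $-2|Y'||d\psi|-3|d\psi|^2$, and hence at least $-|Y'|^2-4|d\psi|^2$. By (3.2) and (6.1),
$$e^{2\psi}\hat S_{-1}\ge\frac1{2m}|Y'|^2+2K|d\psi|-C-\varepsilon,$$
where $C$ is independent of $K$ and $G$.

Where $\hat S_{-1}\ge0$, condition (2.2) holds. At any other point, the last inequality bounds $|Y'|$ and $|d\psi|$ by a constant independent of $K\ge1$ and $G$. At such a point the last term of (6.2) is at least $-C_1|d\psi|$ for both values of $N$, with $C_1$ again independent of $K$ and $G$.

Fix $K\ge C_1$. At these points (6.1) and (6.2) give
$$e^{2\psi}\hat S_N\ge S_N'-\varepsilon\qquad\text{for }N=n\text{ and }N=-1.$$
The required lower bounds for $\hat S_n$ and $\hat S_{-1}$ are negative, and $e^{2\psi}\ge1$. So (2.2) holds with $2\varepsilon$ in place of $\varepsilon$.

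The end is unchanged. By Lemma 8, $(X',\hat g,\hat Y)$ has all the properties claimed in Proposition 2.

### Trapped boundary

It remains to treat the case where $m=n$ and $X_D$ meets $\partial X$. Choose a compact domain $B\subset\partial X$ containing $X_D\cap\partial X$ in its interior. Each component of $B$ has a sign for which $H\pm\operatorname{tr}_Bk\le0$.

Near that component, and away from the end, add to $k$ a small cut-off multiple of $\mp g$. This makes the inequality strict on $B$ while keeping $2(\mu-|J|)\ge-\varepsilon$. By Lemma 5, this weaker condition is enough for the $\varepsilon$-admissibility of $X'$.

Choose a normal collar $B\times[0,3c]$, disjoint from the end, whose leaves $B\times\{s\}$ satisfy the strict inequality. Take $c$ so small that $\partial B\times[0,3c]$ misses $X_D$. Choose $X_0\subset X\setminus\partial X$ so that its interior contains both $X_D\setminus(B\times[0,c))$ and $B\times[c,3c]$.

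In Step 2 of Lemma 6, add to $h$ a fixed function supported in a small neighbourhood of
$$(B\times\{c\})\cup(\partial B\times[c,3c]).$$
Give it the sign $\pm$ of the component, and make it large in absolute value near this set. By (4.2), the lift of this set is interior to $\Omega$ for the sign $+$, and exterior for the sign $-$.

Now slide the lifted leaves $B\times\{s\}$ from $s=c$ to $s=3c$, exactly as we slid the half-cylinders. Strict trapping excludes a first contact with $\partial\Omega$. Hence all the limiting boundaries miss the interior of the lifted $B\times[c,3c]$.

Let $U$ be the interior of $X_0$ minus the support of the added function. The paths considered at the start of this section project into $X_D$ and cannot enter $B\times[0,3c)$. They again stay in a compact subset of $\tilde U$, and the rest of the proof is unchanged. ∎

## 7. Proof of Proposition 3

We adapt the monotonicity formula of Brendle and Hung [6, §2] to the alternative (2.2) and to incomplete surfaces.

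On $X_*=X\setminus\{z<z_*\}$, let $w$ be the distance to $\Gamma$ and let $K$ be the Gauss curvature. Put $s_1=\min\{D,\sup w\}$.

We use the Fiala–Hartman theory of parallel curves ([21, Chapter 4]; see [6, §2] for this form). It gives a function $l\ge0$ on $[0,s_1)$, with $l(0)=l(0+)=|\Gamma|$, such that $l(s)-Cs$ is nonincreasing for some $C$. For almost every $s$, the set $\{w=s\}$ is a finite union of disjoint piecewise smooth closed curves of total length $l(s)$, and
$$l'(s)\le2\pi\chi(\{w\le s\})-\int_\Gamma\kappa-\int_{\{w\le s\}}K .$$
These statements concern only the compact set $\{w\le D\}$, beyond which we may cap off the surface. The surface $\{w\le s\}$ is connected and has at least two boundary curves, so $\chi(\{w\le s\})\le0$.

Define the absolutely continuous function
$$I(s)=I_0+\int_{\{w\le s\}}(K-\operatorname{div}Y),\qquad I_0=\int_\Gamma\big(\kappa+Y(\eta)\big).$$
The divergence theorem gives $I\le-l'+\int_{\{w=s\}}|Y|$ almost everywhere. For a smooth function $h(s)\ge0$ it follows that
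$$(I-hl)'-h\,(I-hl)\ge\int_{\{w=s\}}\big(K-\operatorname{div}Y-h|Y|+h^2-h'\big).$$

In dimension two,
$$S_n=2K-2\operatorname{div}Y-\tfrac{n-1}{n-2}|Y|^2,\qquad S_{-1}=2K-2\operatorname{div}Y-\tfrac23|Y|^2 .$$
Complete the square in $|Y|$ in each case of (2.2), using $\varepsilon\le a^2/2$ in the second. This gives
$$K-\operatorname{div}Y-h|Y|+h^2\ge\Phi(h):=\min\Big\{\frac{n}{2(n-1)}(h^2-a^2),\ \frac14(h^2-a^2)\Big\}.$$
The singular part of the derivative of $-hl$ is nonnegative. Therefore
$$h'=\Phi(h)\quad\Longrightarrow\quad e^{-\int_0^sh}\,(I-hl)\ \text{ is nondecreasing.}\tag{7.1}$$
The minimum defining $\Phi$ is its first entry for $h\le a$, and its second entry for $h\ge a$.

**Case 1: $s_1=D$.** Take $h=a\coth\big(a(D-s)/4\big)$, which solves $h'=\Phi(h)$. The function $I$ is bounded, while $\int_0^Dh=\infty$. So (7.1) forces $I_0\le h(0)|\Gamma|=a\coth(aD/4)\,|\Gamma|$.

**Case 2: $s_1<D$.** Now $X_*$ is compact. By Gauss–Bonnet, $I(s)\to2\pi\chi(X_*)\le2\pi$ as $s\to s_1$. Take
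$$h=a\tanh\frac{na(s_1-s)}{2(n-1)},$$
which also solves $h'=\Phi(h)$. Put $\sigma=1-h(0)^2/a^2$. Then
$$e^{-\int_0^{s_1}h}=\sigma^{(n-1)/n},\qquad a-h(0)\ge\tfrac12(n-1)\sigma .$$
By (7.1), $I_0-h(0)|\Gamma|\le2\pi\sigma^{(n-1)/n}$. Young's inequality now gives
$$2\big(I_0-a|\Gamma|\big)\le4\pi\sigma^{(n-1)/n}-(n-1)\sigma|\Gamma|\le\Big(\frac{4\pi}n\Big)^n|\Gamma|^{1-n}.$$

In both cases the asserted inequality holds. This proves Proposition 3 and completes the proof of Theorem 1. ∎

## References

1. L. Andersson, M. Mars, W. Simon, *Stability of marginally outer trapped surfaces and existence of marginally outer trapped tubes*, Adv. Theor. Math. Phys. 12 (2008).
2. L. Andersson, J. Metzger, *The area of horizons and the trapped region*, Comm. Math. Phys. 290 (2009).
3. H. Barzegar, P. Chruściel, M. Hörzinger, M. Maliborski, L. Nguyen, *Remarks on the energy of asymptotically Horowitz–Myers metrics*, Phys. Rev. D 101 (2020), 024007.
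4. Y. Bi, T. Hao, S. He, Y. Shi, J. Zhu, *A proof for the Riemannian positive mass theorem up to dimension 19*, preprint, 2026.
5. Y. Bi, J. Zhu, *Positive scalar curvature obstructions via singular dimension descent*, arXiv:2606.20528.
6. S. Brendle, P.-K. Hung, *Systolic inequalities and the Horowitz–Myers conjecture*, arXiv:2406.04283.
7. S. Brendle, P.-K. Hung, *The rigidity statement in the Horowitz–Myers conjecture*, arXiv:2504.16812.
8. S. Brendle, Y. Wang, *A dimension descent scheme for the positive mass theorem in arbitrary dimension*, arXiv:2604.08473.
9. S. Brendle, Y. Wang, *On the spacetime positive energy theorem in arbitrary dimension*, arXiv:2604.18561.
10. P. Chruściel, M. Herzlich, *The mass of asymptotically hyperbolic Riemannian manifolds*, Pacific J. Math. 212 (2003).
11. P. Chruściel, D. Maerten, P. Tod, *Rigid upper bounds for the angular momentum and centre of mass of non-singular asymptotically anti-de Sitter space-times*, JHEP 11 (2006), 084.
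12. M. Eichmair, *The Plateau problem for marginally outer trapped surfaces*, J. Differential Geom. 83 (2009).
13. M. Eichmair, L.-H. Huang, D. Lee, R. Schoen, *The spacetime positive mass theorem in dimensions less than eight*, J. Eur. Math. Soc. 18 (2016).
14. G. Galloway, T.-Y. Tsang, *Positive mass theorems for manifolds with asymptotically locally hyperbolic toroidal ends*, arXiv:2602.08789.
15. S. Hirsch, M. Khuri, M. Lesourd, Y. Zhang, *The hyperboloidal and spacetime positive mass theorem in all dimensions*, arXiv:2604.24746.
16. G. Horowitz, R. Myers, *The AdS/CFT correspondence and a new positive energy conjecture for general relativity*, Phys. Rev. D 59, 026005; arXiv:hep-th/9808079.
17. M. Lesourd, R. Unger, S.-T. Yau, *The positive mass theorem with arbitrary ends*, J. Differential Geom. 128 (2024).
18. C. Li, *Dihedral rigidity of parabolic polyhedrons in hyperbolic spaces*, SIGMA 16 (2020), 099.
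19. F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.
20. R. Schoen, S.-T. Yau, *Proof of the positive mass theorem II*, Comm. Math. Phys. 79 (1981).
21. K. Shiohama, T. Shioya, M. Tanaka, *The Geometry of Total Curvature on Complete Open Surfaces*, Cambridge University Press, 2003.
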